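\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Sch}{\mathfrak S}
\newcommand{\nn}{\mathbb N}
\newcommand{\cc}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ff}{\mathfrak f}
\newcommand{\be}{\mathbf e}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\con}{\mathsf c}
\newcommand{\code}{\mathsf{code}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
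\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pl}{pl}

\begin{document}

\title[Approximating coefficients of Schubert polynomials]{All coefficients of Schubert polynomials \\ can be approximated in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{Schubert--Kostka number} $K_{w,a}$ is the coefficient of $x^a$ in the Schubert polynomial~$\Sch_w$. We give a fully polynomial randomized approximation scheme for these numbers, with no restriction on $w$ or~$a$. The scheme extends to coefficients of arbitrary products of Schubert polynomials, and to intersection numbers of any Schubert class on the flag variety with any number of special classes of the same kind.

For the proof, we remove the variables of $\Sch_w$ one at a time, in an order dictated by a convex program, and run a random walk on the resulting sequences of permutations. We bound its spectral gap by applying the Hodge index theorem to degenerating families of curves.
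\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{Foreword}
Schubert polynomials give rise to two families of nonnegative integers, the \emph{Schubert coefficients} $c_{u,v}^w$ and the \emph{Schubert--Kostka numbers} $K_{w,a}$:
\[
\Sch_u\cdot\Sch_v\,=\,\sum_w c_{u,v}^w\,\Sch_w\,,\qquad \Sch_w\,=\,\sum_a K_{w,a}\,x^a .
\]
Each family determines the other. Every $K_{w,a}$ is a Schubert coefficient \cite{BS98}. Conversely, Postnikov and Stanley \cite{PS09} showed that for $u,v,w\in S_n$,
\begin{equation}\label{eq:PS}
c_{u,v}^w\,=\,\sum_{\sigma\in S_n}\mathrm{sign}(\sigma)\,\big[x^{\sigma\rho}\big]\big(\Sch_u\,\Sch_v\,\Sch_{w_\circ w}\big),\qquad \rho=(n-1,\ldots,1,0).
\end{equation}

Pak and Slonim \cite{PS26} expressed the terms of \eqref{eq:PS} through integer points in polytopes. They deduced that stretched Schubert coefficients are eventually quasi-polynomial, which Alexandersson \cite{Ale26} improved to eventual polynomiality. They also obtained a counting algorithm. It takes polynomial time when the Lehmer codes are supported on an interval of bounded length, and exponential time in general.

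What can be done in polynomial time for \emph{all} permutations? Exact counting is $\#\mathsf P$-hard for both families, see \cite{ARY21,HY26} for precise statements, so the natural goal is approximation with a small relative error. In this paper we reach this goal for all Schubert--Kostka numbers, and for every term of~\eqref{eq:PS}. We do not reach it for the alternating sum, see~$\S$\ref{ss:fin-LR}.

\subsection{Main results}
A \emph{fully polynomial randomized approximation scheme} (FPRAS) for a nonnegative quantity $K$ is a randomized algorithm which, given $\ve,\delta\in(0,1)$, returns a number between $(1-\ve)K$ and $(1+\ve)K$ with probability at least $1-\delta$. Its running time must be polynomial in the input size, $1/\ve$ and $\log(1/\delta)$. Permutations are always given in one-line notation, and rational numbers in binary.

\begin{thm}\label{t:main}
There is an FPRAS for the Schubert--Kostka numbers $K_{w,a}$, where $w\in S_n$ and $a\in\nn^n$ are arbitrary.
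\end{thm}

In other words, one can approximately count pipe dreams of a given permutation with a given number of crosses in each row. We prove a more general statement. A \emph{specialization} of $\Sch_w$ is a polynomial obtained by replacing each $x_i$ with a nonnegative rational multiple of one of the variables $\xi_1,\ldots,\xi_r$. The same variable may be used many times.

\begin{thm}\label{t:prod}
There is an FPRAS for the coefficient $[\xi^a]\,(f_1\cdots f_s)$, where $f_1,\ldots,f_s$ are specializations of arbitrary Schubert polynomials. Here $r$ and $s$ are part of the input.
\end{thm}

For example, $x_1+\cdots+x_n$ is a Schubert polynomial, so Theorem~\ref{t:prod} contains the theorem of Jerrum, Sinclair and Vigoda on permanents of nonnegative matrices \cite{JSV04}.

\subsection{Prior work and related results}
Vanishing of $K_{w,a}$ can be decided in polynomial time \cite{ARY21}, and vanishing of $c_{u,v}^w$ in probabilistic polynomial time \cite{PR25}. Much less is available on the size of these numbers. For Grassmannian $w$, the $K_{w,a}$ are the usual Kostka numbers, which Leake and Zhang \cite{LZ26} approximate deterministically within a simply exponential factor. Narayanan \cite{Nar14} approximates Littlewood--Richardson (LR) coefficients for triples far from the boundary of the LR cone. Anderson, Panova and Petrov \cite{APP26} study Markov chains on bumpless pipe dreams experimentally.

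Outside of Schubert calculus, the closest results are the recent schemes for common bases of two matroids, by OpenAI \cite{Ope26} and by Chen and Liu \cite{CL26}, which follow the work \cite{ALOV24} on a single matroid. We borrow two ideas from this line of work. One is to reveal a random object step by step, and to use a signature inequality to compare the outcomes of each step through defective objects. The other is to choose external fields by convex programming, as in \cite{CL26} and in the capacity method of Gurvits \cite{Gur09}. We know of no way to present pipe dreams as common bases, and our signature inequality comes from geometry instead.

\subsection{Proof idea}
Give the variable $x_i$ a weight $t_i>0$, and mildly penalize monomials for their distance from~$x^a$. The Lorentzian property of Schubert polynomials \cite{HMMS22} implies that for suitable $t$, almost all of the total weight sits on~$x^a$. So it suffices to sample from such weighted distributions.

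The difficulty is that the ratios $t_i/t_j$ can be exponentially large. Since $\Sch_w$ is not symmetric, we also cannot assume that the $t_i$ are monotone. Ladder moves on pipe dreams can then mix slowly (Example~\ref{ex:ladder}). We therefore let the state space depend on~$t$. We remove the variables from the heaviest to the lightest, and record the Schubert polynomial chosen at each step.

The resulting sequences of permutations label components of degenerate algebraic curves, and the moves of our walk correspond to nodes. We smooth each curve in a family where a node opens at a rate determined by the weight of the corresponding variable. A function on the state space becomes a divisor on the total space, and its self-intersection is controlled by the Dirichlet form of the walk. The Hodge index theorem then gives a spectral gap \emph{independent of~$t$}. The geometry is used only in the analysis, and the algorithm itself is combinatorial.

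\subsection{Applications to Schubert calculus}
Let $\mathsf h_b$ and $\mathsf e_b$ be the complete and elementary symmetric polynomials. The polynomials $\mathsf h_b(x_1,\ldots,x_l)$ and $\mathsf e_b(x_1,\ldots,x_l)$ represent the two kinds of \emph{special Schubert classes} on the flag variety.

\begin{thm}\label{t:pieri}
Given a permutation $w$ and integers $b_j,l_j$ in unary, there is an FPRAS for the coefficient of $\Sch_w$ in the Schubert expansion of each of the products
\[
\prod_{j=1}^m \mathsf h_{b_j}(x_1,\ldots,x_{l_j})\qquad\text{and}\qquad \prod_{j=1}^m \mathsf e_{b_j}(x_1,\ldots,x_{l_j}).
\]
\end{thm}

Thus one can approximately count the flags in an arbitrary Schubert variety whose members meet given general subspaces.

\subsection{Structure of the paper}
Section~\ref{s:back} collects the results that we use. In Section~\ref{s:walk} we define the random walk and state the bound on its spectral gap. We construct the degenerations in Section~\ref{s:geom}, and prove the bound in Section~\ref{s:gap}. Theorems~\ref{t:main}--\ref{t:pieri} are proved in Section~\ref{s:proof}. Open problems are in Section~\ref{s:fin}.

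\section{Basic definitions and background}\label{s:back}

\subsection{Basic notation}
Let $[n]=\{1,\ldots,n\}$. We write $\be_i$ for the unit vectors, $|b|=\sum_i b_i$, $\ell(u)$ for the number of inversions, and $v\lessdot u$ for covers in the Bruhat order. Varieties are over~$\cc$.

Fix a permutation $w$ with no descents after position $m$, and let
\[
\ell:=\ell(w)\ge 1,\qquad N:=\ell+m+2.
\]
For $0\le k\le m$, let $W_k$ be the set of $u\in S_N$ with no descents after position~$k$. Since $u(i)\le i+\ell(u)$, it contains every permutation of length at most $\ell+1$ with no descents after~$k$.

\subsection{Schubert polynomials}\label{ss:sch}
See \cite{Man01} for the background. The $\Sch_u$ with $u\in W_k$ and $\ell(u)\le \ell+1$ form a basis of the polynomials in $x_1,\ldots,x_k$ of degree at most $\ell+1$. By the pipe dream formula, $\Sch_w(1,\ldots,1)\le (mN)^\ell$.

All pipe dreams are obtained from the bottom one by ladder moves \cite{BB93}. Hence $x^{\code(u)}$ has coefficient~$1$ in $\Sch_u$ and is the leading monomial in the reverse lexicographic order. It is also the unique monomial $x^b$ of $\Sch_u$ which maximizes $\sum_i ib_i$.

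\subsection{Flag varieties}
Let $\PP=\PP(\cc^N)$, and let $X_k$ be the variety of flags $F_1\subset\cdots\subset F_k\subset\cc^N$ with $\dim F_i=i$. Let $B$ and $B^+$ be the groups of lower and upper triangular matrices. For $u\in W_k$, let $X^u_\circ$ and $X_u^\circ$ be the $B$-orbit and the $B^+$-orbit of the coordinate flag of~$u$, and let $X^u$ and $X_u$ be their closures. Then $\codim X^u=\dim X_u=\ell(u)$. The class $[X^u]$ is $\Sch_u$, where $x_i=c_1\big((F_i/F_{i-1})^*\big)$, and the classes $[X_u]$ form the dual basis. Put $\lambda(q):=\mathrm{diag}(1,q,\ldots,q^{N-1})$.

\begin{thm}[{Brion \cite[$\S$3.1]{Bri05}}]\label{t:diag}
Let $\tau\ge1$, and let $\cD\subset X_k\times X_k\times\cc$ be the closure of $\{(\lambda(q^\tau)F,\,F,\,q): q\ne0\}$. As a set, the fiber of $\cD$ over $q=0$ is
\[
\bigcup_{v}X_v\times X^v\,=\,\bigsqcup_{v\le u}X_v^\circ\times X^u_\circ\,.
\]
\end{thm}

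Moreover, $\cD\to\cc$ is smooth along $X_v^\circ\times X^v_\circ$. Indeed, in the standard affine chart centered at $v$, the group $\lambda$ acts diagonally with nonzero weights. So $\cD$ is given there by one equation for each coordinate $x$, of the form $x'=q^ax$ or $x=q^ax'$ with $a>0$.

\begin{thm}[{Brion \cite{Bri03}}]\label{t:normal}
If the class of an irreducible subvariety of a flag variety $G/P$ is a sum of distinct Schubert classes, then the subvariety is normal.
\end{thm}

\begin{thm}[{Magyar \cite{Mag05}}]\label{t:magyar}
The group $B$ has finitely many orbits on $\PP\times X_k$. To a point $(z,F)$ attach the dimensions of the projections of $F_i$ and of $F_i+z$ to the first $a$ coordinates, for all $0\le i\le k$ and $a\in[N]$. One orbit lies in the closure of another if and only if each of these numbers for the first orbit is at most the same number for the second.
\end{thm}

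We also use the \emph{Bertini--Kleiman theorem} \cite{Kle74} in the following form. Take a space of sections which generates a vector bundle on a smooth variety. Then a general section is transversal to any given map from a smooth variety to the bundle, and pulls back any given normal subvariety to a normal subscheme.

\subsection{Surfaces}\label{ss:surf}
On a complete normal surface, we intersect Weil divisors using Mumford's pairing \cite{Mum61}, defined by pulling back to a resolution. It extends the usual pairing with Cartier divisors. It is nonnegative on effective divisors with no common component, where it is a sum of local terms. Let $\ff$ be the fiber class of a morphism from an irreducible surface onto~$\PP^1$. By the \emph{Hodge index theorem}, the pairing is negative semidefinite on real divisors $D$ with $D\cdot\ff=0$.

\subsection{Lorentzian polynomials}
Let $f=\sum_b K_b\,\xi^b$ be a specialization of $\Sch_w$ in $r\ge2$ variables. Put $\bar b:=(\ell+1,\ldots,\ell+1)-b$ and $n_0:=r(\ell+1)-\ell$. Define a linear functional on forms of degree $n_0$ in $h_1,\ldots,h_r$ by $\langle h^{\bar b}\rangle:=K_b$, and by zero on the other monomials.

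\begin{thm}[{\cite{BH20,HMMS22,RSW23}}]\label{t:lor}
The support of $f$ is the set of integer points of an integral generalized permutohedron. If $\Pi$ is a product of $n_0-2$ linear forms with nonnegative coefficients, then the matrix $\big(\langle h_ih_j\Pi\rangle\big)_{i,j}$ has at most one positive eigenvalue.
\end{thm}

Indeed, both statements hold when $\sum_b K_b\,\xi^{\bar b}/\bar b!$ is Lorentzian \cite{BH20}. This property was proved for Schubert polynomials in \cite{HMMS22}, and it is preserved by nonnegative linear substitutions in~$f$ \cite{RSW23}, see also \cite{Alu24}.

\section{From Schubert polynomials to a random walk}\label{s:walk}

Fix positive integers $t_1,\ldots,t_m$, the \emph{weights} of $x_1,\ldots,x_m$. Rename the variables $y_1,\ldots,y_m$ so that their weights $\tau_1,\ldots,\tau_m$ satisfy
\[
\tau_1\le\tau_2\le\cdots\le\tau_m\,.
\]
Until Section~\ref{s:proof}, exponent vectors refer to $y_1,\ldots,y_m$. For $u\in W_k$, let $\Sch^{(k)}_u$ be the polynomial $\Sch_u$ evaluated at $y_1,\ldots,y_k$ \emph{listed in their original order}. Thus $\Sch_w^{(m)}=\Sch_w$.

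\subsection{Removing a variable}
Suppose that $y_k$ is in position $p$ of this list. Let $\Omega_k\subset\PP\times X_k\times X_{k-1}$ consist of the triples $(z,F,F')$ such that
\[
z\subset F_p\,,\qquad F'_j=F_j\ \ (j<p),\qquad F'_{j-1}\subset F_j\ \ (j\ge p).
\]
This is a tower of projective bundles over $X_k$, so it is smooth and irreducible. Rules like the next one go back to \cite{BS98,LRS06}. We include a proof since we need its geometric form.

\begin{lemma}\label{l:branch}
There is a relation $u\to v$, between $u\in W_k$ with $\ell(u)\le\ell+1$ and $v\in W_{k-1}$, such that
\begin{equation}\label{eq:branch}
\Sch_u^{(k)}\,=\,\sum_{u\to v}y_k^{\ell(u)-\ell(v)}\,\Sch_v^{(k-1)}.
\end{equation}
In polynomial time, one can test whether $u\to v$, and find some such $v$ for a given~$u$. If $y_k$ is read as the hyperplane class of $\PP$, then \eqref{eq:branch} is the pushforward of $[X^u]$ from $\Omega_k$ to $\PP\times X_{k-1}$.
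\end{lemma}

\begin{proof}
The map $\Omega_k\to\PP\times X_{k-1}$ is an isomorphism where $z\not\subset F'_{k-1}$, since there $F_j=F'_{j-1}+z$ for $j\ge p$. The remaining locus has codimension $N-k+1>\ell+1$. This gives the last statement.

Let $d=\ell(u)-\ell(v)\ge0$. The coefficient of $y_k^d\,\Sch_v^{(k-1)}$ is therefore the integral of $y_k^{N-1-d}[X^u]$ over the preimage of $X_v$ in~$\Omega_k$. All flags in $X_v$ lie in the hyperplane $H$ where the last coordinate is zero. So at a general point of the preimage we have $F'_{j-1}=F_j\cap H$ for $j\ge p$. Hence the preimage maps birationally onto the bundle $\PP(F_p)$ over $X_{\hat v}$, where $\hat v\in W_k$ begins with $v(1),\ldots,v(p-1),N,v(p),\ldots,v(k-1)$. Pushing forward, we see that our coefficient equals the coefficient of $\Sch_{\hat v}$ in $\mathsf h_s(x_1,\ldots,x_p)\,\Sch_u$, where $s=N-p-d$.

By the Pieri rule \cite{Sot96}, this coefficient is $0$ or~$1$. It is $1$ if and only if $\hat v=u\,(a_1\,b_1)\cdots(a_s\,b_s)$, where $a_i\le p<b_i$, the $b_i$ are distinct, and every transposition increases the length. Transpositions with different $a_i$ are disjoint. Those with the same $a_i$ are determined, in order, by a cycle of $u^{-1}\hat v$. So the condition can be tested in polynomial time. Finally, comparing leading monomials shows that $u\to v$ when $\code(v)$ is $\code(u)$ with the $p$-th entry deleted.
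\end{proof}

\subsection{The graph}
Consider sequences $\bw=(w_m,\ldots,w_0)$ with $w_j\in W_j$ and $w_m=w$. The \emph{content} of $\bw$ is given by $b_j(\bw):=\ell(w_j)-\ell(w_{j-1})$. We call $\bw$ a \emph{path} if $w_j\to w_{j-1}$ for all~$j$. By~\eqref{eq:branch},
\[
\Sch_w\,=\,\sum_{\text{paths }\bw}y^{b(\bw)}.
\]
For $1\le j<m$, an \emph{edge of level $j$} is a pair $\gamma=(\bv,\bu)$ of sequences which differ only at index~$j$, such that
\[
w=v_m\to\cdots\to v_j\,\lessdot\,u_j\to\cdots\to u_0\,.
\]
We call $\bv$ the \emph{lower end} and $\bu$ the \emph{upper end}. Neither has to be a path. The content of the edge is $b(\gamma):=b(\bv)+\be_j\in\nn^m$. Let $\Gamma$ be the graph with these edges, whose vertices are all paths and all ends of edges. The neighbors of a vertex can be listed in polynomial time.

\subsection{The walk}
A \emph{volume weight} is a positive function on $\{b\in\nn^m:|b|=\ell\}$ of the form
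\[
\omega(b)\,=\,\int_{M_\omega} L_1^{b_1}\cdots L_m^{b_m},
\]
where the $L_j$ are globally generated line bundles on a smooth irreducible projective variety $M_\omega$ of dimension~$\ell$. We say that $\omega$ is \emph{$R$-balanced} if
\begin{equation}\label{eq:bal}
\frac{\omega(b+\be_i)}{\tau_i}\,\le\,R\,\frac{\omega(b+\be_j)}{\tau_j}\qquad\text{for all $i,j\in[m]$ and $|b|=\ell-1$.}
\end{equation}
Fix such a weight. Put $\omega(\bw):=\omega(b(\bw))$ for paths, and $\omega(\bw):=0$ for other vertices. For $|b|=\ell+1$ and for an edge $\gamma$ of level $j$, define
\[
\hat\omega(b):=\max_{i\,:\,b_i>0}\tau_i\,\omega(b-\be_i),\qquad
\con(\gamma):=\frac{\hat\omega(b(\gamma))}{\tau_{j+1}}\,,\qquad
\nu(\bw):=\omega(\bw)+\sum_{\gamma\ni\bw}\con(\gamma).
\]
From a vertex $\bw$, the walk crosses each edge $\gamma\ni\bw$ with probability $\con(\gamma)/(2\nu(\bw))$, and otherwise stays put. It is lazy, and reversible with respect to~$\nu$.

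\begin{thm}\label{t:gap}
For all weights $t$ and every $R$-balanced volume weight, the spectral gap of the walk is at least $1/(80N^{12}R^2)$. Moreover, $\sum_\bw\nu(\bw)\le 8N^4R\,\sum_\bw\omega(\bw)$.
\end{thm}

\begin{ex}\label{ex:ladder}
Let $\Sch_w=x_1+x_2+x_3$ and $t=(T,1,T)$, and give the monomial $x_i$ weight~$t_i$. Ladder moves connect $x_3$ to $x_1$ only through $x_2$. So a reversible walk which uses only these moves has gap $O(1/T)$. In our notation $(y_1,y_2,y_3)=(x_2,x_1,x_3)$. The paths for $x_3$ and $x_1$ are joined in $\Gamma$ by an edge with $\con(\gamma)=T$.
\end{ex}

For a real function $\vp$ on the vertices, let
\[
\|\vp\|^2:=\sum_\bw\omega(\bw)\,\vp(\bw)^2,\qquad \cE(\vp):=\sum_{\gamma=(\bv,\bu)}\con(\gamma)\,\big(\vp(\bu)-\vp(\bv)\big)^2 .
\]
The following inequality is the heart of the paper. We prove it in Section~\ref{s:gap}.

\begin{prop}\label{p:poincare}
If $\sum_\bw\omega(\bw)\vp(\bw)=0$, then $\|\vp\|^2\le 4N^8R\;\cE(\vp)$.
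\end{prop}

The next lemma takes care of vertices which are not paths.

\begin{lemma}\label{l:monk}
For every $\vp$, we have $\sum_\bw\nu(\bw)\,\vp(\bw)^2\le 8N^4R\,\big(\|\vp\|^2+\cE(\vp)\big)$.
\end{lemma}

\begin{proof}
Put $\theta_j:=m+1-i$ if $y_j=x_i$. By Monk's rule, for $v\in W_j$ with $\ell(v)\le\ell$,
\[
(\theta_1y_1+\cdots+\theta_jy_j)\,\Sch_v^{(j)}\,=\,\sum_{u\in W_j,\ v\lessdot u}\mu_j(v,u)\,\Sch_u^{(j)},\qquad 1\le\mu_j(v,u)\le m.
\]
Expand both sides by \eqref{eq:branch}. For every $v'\in W_{j-1}$ we get
\begin{equation}\label{eq:monk}
\sum_{u\,:\,v\lessdot u\to v'}\mu_j(v,u)\,=\,\theta_j\mathbf 1_{v\to v'}+\sum_{v''\,:\,v\to v''\lessdot v'}\mu_{j-1}(v'',v').
\end{equation}
For an edge $\gamma=(\bv,\bu)$ of level $j$, write $\mu(\gamma)=\mu_j(v_j,u_j)$. Let $S_0:=0$ and
\[
S_j:=\sum_{\gamma=(\bv,\bu)\text{ of level }j}\mu(\gamma)\,\hat\omega(b(\gamma))\,\vp(\bv)^2 .
\]
Take a sequence $\bv$ with $v_i\to v_{i-1}$ for all $i\ne j$, and apply \eqref{eq:monk} to $v=v_j$ and $v'=v_{j-1}$. The sum on the left runs over edges of level $j$ with lower end~$\bv$. The sum on the right runs over edges of level $j-1$ with upper end~$\bv$. All these edges have content $b(\bv)+\be_j$. Therefore
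\[
S_j\,=\,\theta_j\sum_{\text{paths }\bv}\hat\omega(b(\bv)+\be_j)\,\vp(\bv)^2+\sum_{\gamma=(\bv,\bu)\text{ of level }j-1}\mu(\gamma)\,\hat\omega(b(\gamma))\,\vp(\bu)^2 .
\]
We have $\hat\omega(b+\be_j)\le R\tau_j\,\omega(b)$ by \eqref{eq:bal}, and $\hat\omega(b(\gamma))=\tau_j\con(\gamma)$ on level $j-1$. By the triangle inequality,
\[
\sqrt{S_j}\,\le\,\sqrt{S_{j-1}}+\sqrt{mR\tau_j}\,\Big(\|\vp\|+\sqrt{\cE(\vp)}\Big).
\]
Since the $\tau_j$ are nondecreasing, $S_j\le 2m^3R\,\tau_{j+1}\big(\|\vp\|^2+\cE(\vp)\big)$. Dividing by $\tau_{j+1}$ and summing over~$j$ gives
\[
\sum_{\gamma=(\bv,\bu)}\con(\gamma)\,\vp(\bv)^2\,\le\,2m^4R\,\big(\|\vp\|^2+\cE(\vp)\big).
\]
It remains to use $\vp(\bu)^2\le2\vp(\bv)^2+2(\vp(\bu)-\vp(\bv))^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Subtract a constant from $\vp$ so that Proposition~\ref{p:poincare} applies. Then Lemma~\ref{l:monk} gives $\sum\nu\vp^2\le40N^{12}R^2\,\cE(\vp)$. The Dirichlet form of the walk with respect to $\nu$ is $\cE/2$, so the first claim follows. For the second claim, take $\vp=1$ in Lemma~\ref{l:monk}.
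\end{proof}

\section{Constructing the degenerations}\label{s:geom}

Throughout this section, $k\in[m]$ is fixed, and $y_k$ is the hyperplane class of~$\PP$.

\subsection{Admissible varieties}
An irreducible closed $B$-stable subvariety $O\subset\PP\times X_{k-1}$ is \emph{admissible} if $\codim O\le\ell$, and for some set $S(O)\subset W_{k-1}$ we have
\[
[O]\,=\,\sum_{v\in S(O)}y_k^{\codim O-\ell(v)}\,[X^v].
\]
It is normal by Theorem~\ref{t:normal}, and has an open $B$-orbit by Theorem~\ref{t:magyar}. For $u\in W_k$ with $\ell(u)\le\ell$, let $O_u$ be the image of $\{(z,F,F')\in\Omega_k:F\in X^u\}$. By Lemma~\ref{l:branch}, it is admissible with $S(O_u)=\{v:u\to v\}$.

The next lemma is a form of the geometric vertex decomposition \cite{KMY09}. Let $\hat O\subset\cc^N\times X_{k-1}$ be the cone over~$O$. The \emph{height} of $O$ is the least $a$ such that $\hat O$ is the preimage of a subvariety of $\cc^a\times X_{k-1}$, under the projection to the first $a$ coordinates. Height zero means that $O=\PP\times X^v$ for some~$v$.

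\begin{lemma}\label{l:split}
Let $O$ be admissible of height $a\ge1$. Then $O$ is a divisor in an admissible variety $O'$, which has distinct admissible divisors $Y_1,\ldots,Y_s$ with $s\ge0$, such that:

\textup{(i)} $O',Y_1,\ldots,Y_s$ have height less than $a$;

\textup{(ii)} $S(O)=S(O')\sqcup S(Y_1)\sqcup\cdots\sqcup S(Y_s)$;

\textup{(iii)} there is a rational function $P(z,F)$ on $\hat O'$, homogeneous of degree one in $z$, with
\[
\dv P=\hat O-\hat Y_1-\cdots-\hat Y_s\qquad\text{and}\qquad P(\lambda(q)z,\lambda(q)F)=q^{a-1}P(z,F).
\]
\end{lemma}

\begin{proof}
Work in $\cc^a\times X_{k-1}$, on which $B$ acts. Let $U$ be the closure of the image of $\hat O$ in $\cc^{a-1}\times X_{k-1}$, and put $\hat O':=U\times\cc$. Then $\hat O$ is a prime divisor of $\hat O'$ which dominates~$U$. Let $P$ be the monic minimal polynomial over $\cc(U)$ of the $a$-th coordinate on~$\hat O$, viewed as a rational function on $\hat O'$. Let $n\ge1$ be its degree.

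By uniqueness, $P$ is homogeneous of degree $n$ in~$z$, and a matrix in $B$ multiplies it by the $n$-th power of its $a$-th diagonal entry. The order of $P$ along a divisor pulled back from the normalization of $U$ is the least order of a coefficient. This is at most zero since $P$ is monic. Hence $\dv P=\hat O-\sum n_i\hat Y_i$, where $n_i\ge1$, and the $\hat Y_i$ are $B$-stable cones pulled back from~$U$. Therefore
\[
[O]\,=\,n\,y_k[O']+\sum_i n_i[Y_i].
\]
The class of a subvariety is a nonzero combination of Schubert classes with coefficients in~$\nn$. Since $\ell<N-1$, multiplication by $y_k$ kills no term of $[O']$. All coefficients of $[O]$ are at most one, so $n=n_i=1$, and the lemma follows.
\end{proof}

For linearly independent $z_1,\ldots,z_j\in\cc^N$, let $F(z_1,\ldots,z_j)\in X_j$ be the flag they span when listed in the original order of $y_1,\ldots,y_j$. For $Y\subset\PP\times X_{k-1}$, let $\widetilde Y$ be the set of $k\times N$ matrices with independent rows $z_1,\ldots,z_k$ such that $(z_k,F(z_1,\ldots,z_{k-1}))\in Y$. If $Y$ is admissible, then $\widetilde Y$ is irreducible and normal.

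\begin{lemma}\label{l:minor}
Let $Y$ be admissible. There is a product $\Delta_Y$ of at most $2mN$ minors which is not identically zero on $\widetilde Y$, and which vanishes on $\widetilde{Y'}$ for every admissible $Y'\not\supset Y$.
\end{lemma}

\begin{proof}
Each of the $2kN$ numbers in Theorem~\ref{t:magyar} for $\PP\times X_{k-1}$ is the rank of a submatrix. In each of these submatrices, choose a largest minor which is not identically zero on $\widetilde Y$, and take the product. If $Y'\not\supset Y$, then one of the ranks is smaller on all of $\widetilde{Y'}$, so one factor vanishes.
\end{proof}

\subsection{The family}\label{ss:family}
Let $M$ be a smooth projective variety of pure dimension at most $\ell$, with globally generated line bundles $L_1,\ldots,L_k$. Let $q$ be the coordinate on $\PP^1$, and let $\ff$ be the class of a fiber over~$\PP^1$. We write line bundles additively. On $M\times\PP^1$, put
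\[
A_j:=L_j+(N-1)T_j\,\ff,\qquad\text{where}\quad T_j:=\tau_1+\cdots+\tau_j\le m\tau_j\,.
\]
For $j\in[k]$ and $a\in[N]$, choose a general section $s_{ja}$ of $L_j+(a-1)T_j\ff$. Let $s_j:=(s_{j1},\ldots,s_{jN})$ and
\begin{equation}\label{eq:z}
z_j\,:=\,q^{(N-1)T_j}\,\lambda(q^{-T_j})\,s_j\,.
\end{equation}
The entries $q^{(N-a)T_j}s_{ja}$ of $z_j$ are sections of~$A_j$. At every point with $q\ne0$, including $q=\infty$, their values can be prescribed freely. So the Bertini--Kleiman theorem applies there to the matrix $z$ with rows~$z_j$. Since $\dim M+1<N-k+1$, these rows are independent wherever $q\ne0$. Similarly, no $s_j$ has a zero.

Let $\cD_j\subset X_j\times X_j\times\cc$ be the variety of Theorem~\ref{t:diag} with $\tau=\tau_{j+1}$. Consider all tuples consisting of a point $(x,q)\in M\times\cc$ and flags $G^j,F^j\in X_j$ for $1\le j<k$, such that
\[
(G^j,F^j,q)\in\cD_j\qquad\text{and}\qquad \big(s_j(x,q),F^j,G^{j-1}\big)\in\Omega_j\,.
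\]
Here $G^0$ is the point $X_0$. For $q\ne0$, induction on $j$ shows that the only solution is
\begin{equation}\label{eq:flags}
F^j=\lambda(q^{T_j})\,F(z_1,\ldots,z_j),\qquad G^j=\lambda(q^{T_{j+1}})\,F(z_1,\ldots,z_j).
\end{equation}
So we may glue the space of tuples to $M\times(\PP^1\setminus0)$. The result $\cA$ is proper over $M\times\PP^1$.

For admissible $O$, let $\cA(O)\subset\cA$ be given by $(s_k,G^{k-1})\in O$ for $q\neq\infty$, and by $z\in\widetilde O$ for $q\ne0$. The two conditions agree on the overlap because $O$ is stable under~$\lambda$. Let $\cZ(O,M)$ be the closure of the part of $\cA(O)$ where $q\ne0$. This part is normal, of pure dimension $\dim M+1-\codim O$.

\subsection{The special fiber}
The \emph{type} of a point of $\cA$ with $q=0$ is the list of pairs $v_j\le u_j$ such that $G^j\in X^\circ_{v_j}$ and $F^j\in X_\circ^{u_j}$. Its \emph{gap} is $\sum_j(\ell(u_j)-\ell(v_j))$. A type of gap zero is a sequence $(w_{k-1},\ldots,w_1)$, which we call a \emph{label}. A type of gap one has $v_j\lessdot u_j$ for a single~$j$, and it \emph{joins} the two labels $\bv$ and~$\bu$. With $v_0:=\mathrm{id}$, put
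\[
d_k:=\codim O-\ell(v_{k-1}),\qquad d_j:=\ell(u_j)-\ell(v_{j-1})\quad(j<k).
\]
We call a type \emph{valid} for $O$ if $v_{k-1}\in S(O)$, and $u_j\to v_{j-1}$ for all $j<k$.

\begin{lemma}\label{l:fiber}
\textup{(i)} Let $\dim M=\codim O$. Then $\cZ(O,M)\to\PP^1$ is \'etale over $0$, and all points over $0$ have gap zero. The number of points with a given label is $\int_ML^d$ if the label is valid, and zero otherwise.

\textup{(ii)} Let $\dim M=\codim O+1$, and let $\cS$ be the normalization of the surface $\cZ(O,M)$. At a general point of each component of the fiber $\cS_0$, the gap is zero and $(s_k,G^{k-1})$ lies in the open orbit of~$O$. Write $\cS_0=\sum C_\bw$, grouping components by their labels. A point of gap zero lies only on the curve $C_\bw$ with its own label. Curves $C_\bv$ and $C_\bu$ with different labels are disjoint unless they are joined by a valid type with $v_j\lessdot u_j$, and then
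\[
C_\bv\cdot C_\bu\,\le\,\frac1{\tau_{j+1}}\int_ML^d .
\]
\end{lemma}

\begin{proof}
\emph{Transversality.} Fix a type and a $B$-orbit $O^*\subset O$. Put
\[
Q_k:=O^*\cap(\PP\times X^\circ_{v_{k-1}}),\qquad Q_j:=\Omega_j\cap\big(\PP\times X_\circ^{u_j}\times X^\circ_{v_{j-1}}\big)\quad(j<k).
\]
The first intersection is transversal because $\mathfrak b+\mathfrak b^+=\mathfrak{gl}_N$. The others are transversal because $\Omega_j$ is $\mathrm{GL}_N$-stable, and $\mathfrak b\oplus\mathfrak b^+$ together with the diagonal spans $\mathfrak{gl}_N\oplus\mathfrak{gl}_N$.

The points of $\cA(O)$ over $0$ with this type and orbit form the fiber product of $\prod Q_j\to\PP^k$ and $(s_1,\ldots,s_k):M\to\PP^k$. It is transversal by the Bertini--Kleiman theorem. So this \emph{stratum} is empty, or smooth of dimension
\begin{equation}\label{eq:dim}
\dim M-\codim O^*-\text{gap}.
\end{equation}
Suppose that the gap is zero and $O^*$ is open. Along the stratum, the product of $M$ and the $\cD_j$ over $\cc$ is smooth over~$\cc$. The conditions defining $\cA(O)$ in it are transversal already on the fiber $q=0$. Hence $\cA(O)\to\PP^1$ is smooth along the stratum, and the stratum lies in $\cZ(O,M)$.

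\emph{Counting.} Suppose that $O^*$ is open and \eqref{eq:dim} is zero. A general map $M\to\PP^k$ misses the image of the boundary of $\prod Q_j$. So the size of the stratum is the integral over $M$ of the product of the pushforwards of the classes $[\overline{Q_j}]$ to~$\PP$. This is zero if some $d_j<0$. Otherwise $\ell(u_j)\le|d|=\dim M\le\ell$ for all $j$, and Lemma~\ref{l:branch} applies. By transversality and duality, the pushforward of $[\overline{Q_j}]$ is the $d_j$-th power of the hyperplane class if $u_j\to v_{j-1}$, and zero otherwise. The same holds for $j=k$, with the condition $v_{k-1}\in S(O)$. Thus the stratum has $\int_ML^d$ points if the type is valid, and none otherwise. This proves~(i).

\emph{Nodes.} In case (ii), formula \eqref{eq:dim} gives the claim on general points. It also shows that every gap is at most one, and that points of gap one lie over the open orbit. We have just counted these points. On $C_\bw$ we have $G^j\in X_{w_j}$ and $F^j\in X^{w_j}$, so every point of $C_\bw$ has $v_j\le w_j\le u_j$ for all~$j$. Hence a point of gap zero lies on one curve, and a point of gap one lies only on $C_\bv$ and~$C_\bu$.

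It remains to show that such a point of $\cA(O)$ contributes at most $1/\tau_{j+1}$ to $C_\bv\cdot C_\bu$. Write $v=v_j$ and $u=u_j=v\,(a\,b)$ with $a<b$, so that $a\le j$. Let $\pl_v$ and $\pl_u$ be the Pl\"ucker coordinates of the $a$-dimensional subspace of a flag, indexed by the first $a$ values of $v$ and of~$u$. The functions
\[
\alpha:=\pl_u(G^j)/\pl_v(G^j)\qquad\text{and}\qquad\beta:=\pl_v(F^j)/\pl_u(F^j)
\]
are regular at our point. On $\cD_j$ they satisfy $\alpha\beta=q^e$, where $e=(u(a)-v(a))\,\tau_{j+1}\ge\tau_{j+1}$. The function $\beta$ is nonzero at general points of $C_\bv$, and $\alpha$ is nonzero at general points of~$C_\bu$. Therefore $\dv\alpha=e\,C_\bv$ near the preimage of our point in~$\cS$.

The variety $X_u$ is normal, hence smooth along $X_v^\circ$. By Monk's rule, $\pl_u/\pl_v$ vanishes there to order one. By the transversality above, the closure of the stratum with label $\bu$ is a smooth curve at our point, with local coordinate~$\alpha$. The curve $C_\bu$ is reduced and maps birationally onto this closure. So the contribution to $C_\bv\cdot C_\bu$ is $1/e$.
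\end{proof}

\section{Proof of Proposition~\ref{p:poincare}}\label{s:gap}

\subsection{Decomposing the variance}
A \emph{cell} is given by a prefix $w=w_m\to\cdots\to w_k$ and an admissible $O\subset\PP\times X_{k-1}$, such that $S(O)\subset\{v:w_k\to v\}$ and $\codim O\le\ell(w_k)$. It consists of the paths with this prefix and with $w_{k-1}\in S(O)$. Every cell is nonempty.

Start with the cell of all paths, where $k=m$ and $O=O_w$. If $O$ has positive height, split the cell into the cells of $O',Y_1,\ldots,Y_s$ given by Lemma~\ref{l:split}. If $O=\PP\times X^v$ and $k>1$, append $v$ to the prefix and replace $O$ by~$O_v$. This does not change the set of paths. The process ends with cells which consist of one path each.

Consider one splitting. Index the parts by $i=0,\ldots,s$, where $0$ stands for~$O'$. Let $Z_i>0$ be the total $\omega$-weight of part~$i$. Let $\psi_i$ be the $\omega$-mean of $\vp$ on part $i$, minus its mean on the whole cell. Then $\sum_iZ_i\psi_i=0$. Put
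\[
\cV:=\sum_{i=0}^sZ_i\,\psi_i^2 .
\]
By the law of total variance, $\|\vp\|^2$ is the sum of $\cV$ over all splittings.

Let $\cE'$ be the part of the sum $\cE(\vp)$ over the edges of level less than $k$ whose lower end $\bv$ has the given prefix and has $v_{k-1}\in S(O')$. We will prove that
\begin{equation}\label{eq:local}
\cV\,\le\,4N^6R\;\cE'.
\end{equation}
For a fixed $k$, the splittings in which a given edge is counted are nested, and their heights are distinct. So every edge is counted at most $mN$ times, and \eqref{eq:local} implies the proposition.

\subsection{The surface}
We have $\codim O\ge1$. Cut $M_\omega$ by $\ell(w_j)-\ell(w_{j-1})$ general members of $|L_j|$ for each $j>k$, and by $\ell(w_k)-\codim O$ general members of $|L_k|$. The result $M$ has dimension $\codim O$. Since $\omega>0$, each $L_j$ is big at every stage, so $M$ is smooth and irreducible by Bertini's theorem. Fix a general divisor $M_0\in|L_k|$ on~$M$, and then general sections as in $\S$\ref{ss:family}.

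Let $\cS$ be the normalization of the surface $\cZ(O',M)$. It contains the strict transforms
\[
\cO,\quad\cY_0,\quad\cY_1,\ldots,\cY_s\qquad\text{of the curves}\qquad \cZ(O,M),\quad \cZ(O',M_0),\quad \cZ(Y_i,M).
\]
These curves are reduced, and no two have a common component. The curve $\cY_0$ is the pullback of $M_0$, so it has class~$L_k$.

Identify labels with sequences by adding the prefix and $w_0=\mathrm{id}$. Extend $\vp$ by zero to sequences which are not vertices of~$\Gamma$. By Lemma~\ref{l:fiber}(i) and the choice of $M$, the curve $\cY_i$ has $\omega(\bw)$ points over $0$ for each path $\bw$ in part~$i$, and no other points over~$0$. Near such a point, $C_\bw=\dv q$. Hence the real divisors
\[
D:=\sum_{i=0}^s\psi_i\,\cY_i\qquad\text{and}\qquad\Phi:=\sum_\bw\vp(\bw)\,C_\bw
\]
satisfy
\[
\cY_i\cdot\ff=Z_i\,,\qquad D\cdot\ff=0,\qquad D\cdot\Phi=\cV.
\]

The surface $\cS$ may be reducible, but $D\cdot\ff=0$ on each component. To see this, let the sections $s_{ja}$ vary. The union of the resulting surfaces over $q\ne0$ is a bundle over $M\times(\PP^1\setminus0)$, whose fiber is the product of $\widetilde{O'}$ and an affine space. So the union is irreducible, and the components of its geometric generic fiber over the space of sections are Galois conjugate. Conjugation preserves $q$ and the curves~$\cY_i$. Thus for general sections, every component of $\cS$ carries the same share of each number $\cY_i\cdot\ff$. In particular, every component maps onto~$\PP^1$.

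Clearly $\Phi\cdot\ff=0$ on each component as well. By $\S$\ref{ss:surf}, the intersection form is negative semidefinite on the span of $D$ and~$\Phi$. Therefore
\begin{equation}\label{eq:hodge}
\cV^2\,\le\,(-D^2)\,(-\Phi^2).
\end{equation}
Now \eqref{eq:local} follows from \eqref{eq:hodge} and the next two lemmas, in which the factors $\tau_k$ cancel.

\subsection{Two intersection numbers}

\begin{lemma}
We have $-\Phi^2\le\cE'/\tau_k$.
\end{lemma}

\begin{proof}
Since $\sum C_\bw$ is a fiber,
\[
-\Phi^2=\sum_{\{\bv,\bu\}}\big(\vp(\bu)-\vp(\bv)\big)^2\;C_\bv\cdot C_\bu\,.
\]
The types of gap one which are valid for $O'$ are exactly the edges $\gamma$ counted in~$\cE'$. As $\codim O'=\codim O-1$, for such a type we have $\int_ML^d=\omega(b(\gamma)-\be_k)\le\hat\omega(b(\gamma))/\tau_k$. So Lemma~\ref{l:fiber}(ii) gives $C_\bv\cdot C_\bu\le\con(\gamma)/\tau_k$.
\end{proof}

\begin{lemma}\label{l:D}
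We have $-D^2\le4N^6R\,\tau_k\cV$.
\end{lemma}

\begin{proof}
Let $A:=A_1+\cdots+A_k$, and note that all $A_j$ are nef. We first show that
\begin{equation}\label{eq:deg}
A\cdot\cY_i\,\le\,N^4R\,\tau_kZ_i\qquad\text{for all }0\le i\le s.
\end{equation}
The curve $\cY_i$ comes from $\cZ(Y,M')$, where $(Y,M')$ is $(O',M_0)$ or $(Y_i,M)$. Fix $r\in[k]$ and a general divisor $H\in|L_r|$ on~$M'$. Then $L_r\cdot\cY_i$ is the number of points of $H\times(\PP^1\setminus0)$ where $z\in\widetilde Y$. These solutions are transversal, so they persist when the entries of each $z_j$ are deformed to general sections of~$A_j$. For general sections, the number of solutions is the integral over $H\times\PP^1$ of the class $[Y]$ evaluated at $y_j=A_j$. By \eqref{eq:branch}, this class is the sum of $A^d=A_1^{d_1}\cdots A_k^{d_k}$ over the paths $\bw$ in part~$i$. Using \eqref{eq:bal} and $T_j\le m\tau_j$, we get
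\[
\int_{H\times\PP^1}A^d\,=\,\sum_{j\,:\,d_j>0}d_j(N-1)T_j\;\omega\big(b(\bw)-\be_j+\be_r\big)\,\le\,\ell NmR\,\tau_r\,\omega(\bw).
\]
Hence $A_r\cdot\cY_i\le\ell NmR\,\tau_rZ_i+NT_rZ_i\le N^3R\,\tau_rZ_i$. Since $\tau_r\le\tau_k$, this proves~\eqref{eq:deg}.

Next, take $\Delta_Y$ from Lemma~\ref{l:minor} for the same~$Y$. Then $\Delta_Y(z)$ is a section of $\sum n_jA_j$ with $0\le n_j\le2mN$. By genericity, it does not vanish identically on any component of $\cS$ or of~$\cY_i$. It vanishes on every $\cY_j$ with $j\ne0,i$. Therefore
\begin{equation}\label{eq:off}
\sum_{j\ne0,i}\cY_i\cdot\cY_j\,\le\,2mN\;A\cdot\cY_i\,.
\end{equation}
Also, $\cY_i\cdot\cY_0=L_k\cdot\cY_i\le A\cdot\cY_i$ and $\cY_0^2\ge0$.

To bound the other self-intersections, take $P$ from Lemma~\ref{l:split}. By \eqref{eq:z} and \eqref{eq:flags},
\[
P\big(z_k,F(z_1,\ldots,z_{k-1})\big)\,=\,q^{(N-a)T_k}\,P(s_k,G^{k-1}).
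\]
The left side is a rational section of $A_k$ on~$\cS$. By transversality, its divisor over $q\ne0$ is $\cO-\cY_1-\cdots-\cY_s$. Since $P$ is invertible on the open orbit, Lemma~\ref{l:fiber}(ii) shows that $P(s_k,G^{k-1})$ has order zero along every component of~$\cS_0$. Thus
\[
A_k+\cY_1+\cdots+\cY_s\ \sim\ \cO+(N-a)T_k\,\cS_0\,.
\]
The right side is effective and has no common component with~$\cY_i$. Intersecting with $\cY_i$ and using \eqref{eq:off} gives $-\cY_i^2\le(2mN+1)\,A\cdot\cY_i$ for $i\ge1$.

Finally, $\cY_i\cdot\cY_j\ge0$ for $i\ne j$, and $-2\psi_i\psi_j\le\psi_i^2+\psi_j^2$. We conclude that
\[
-D^2\,\le\,\sum_i\psi_i^2\Big(\sum_{j\ne i}\cY_i\cdot\cY_j-\cY_i^2\Big)\,\le\,(4mN+2)\sum_i\psi_i^2\;A\cdot\cY_i\,\le\,4N^6R\,\tau_k\cV. \qedhere
\]
\end{proof}

This completes the proof of Proposition~\ref{p:poincare}, and with it the proof of Theorem~\ref{t:gap}.

\section{Proof of Theorems~\ref{t:main}, \ref{t:prod} and \ref{t:pieri}}\label{s:proof}

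\subsection{The setup}
Theorem~\ref{t:main} is a special case of Theorem~\ref{t:prod}. For $u\in S_n$ and $v\in S_{n'}$, the Schubert polynomial of $(u(1)+n',\ldots,u(n)+n',v(1),\ldots,v(n'))$ equals
\[
(x_1\cdots x_n)^{n'}\,\Sch_u(x_1,\ldots,x_n)\,\Sch_v(x_{n+1},\ldots,x_{n+n'}).
\]
A variable which is set to zero can be replaced by a new variable, whose exponent in $\xi^a$ is zero. After this change, the identity above reduces Theorem~\ref{t:prod} to the case of one factor. Clearing denominators, we may assume that
\[
f\,=\,\Sch_w\big(\alpha_1\xi_{\pi(1)},\ldots,\alpha_m\xi_{\pi(m)}\big)\,=\,\sum_bK_b\,\xi^b ,
\]
where $\pi:[m]\to[r]$ and the $\alpha_i$ are positive integers. We may also assume that $r\ge2$, $|a|=\ell\ge1$ and $\ve\le1/10$. We use the notation of Theorem~\ref{t:lor}, and put
\[
Q:=8\,(mN\max_i\alpha_i)^\ell\ \ge\ 8f(1,\ldots,1),\qquad \eta:=1/\lceil4rn_0/\ve\rceil .
\]
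For $b\in\nn^r$ with $|b|=\ell$, and for a positive vector $s=(s_1,\ldots,s_r)$, define
\[
g(b):=\big[h^{\bar b}\big]\prod_{i=1}^r\big(h_i+\eta(h_1+\cdots+h_r)\big)^{\bar a_i},\qquad Z(s):=\sum_bK_b\,g(b)\,s^{b-a}.
\]
Then $g(a)\ge1$ and $0<g(b)\le(1+r\eta)^{n_0}\le2$.

\subsection{Isolating one coefficient}

\begin{lemma}\label{l:tilt}
Let $Z_*$ be the minimum of $Z(s)$ over $s\in[1,Q^r]^r$. If $K_a>0$, then $K_a\le Z_*\le e^\ve K_a$. If $K_a=0$, then $Z_*\le1/4$.
\end{lemma}

\begin{proof}
Suppose that $K_a=0$. By Theorem~\ref{t:lor}, there is $I\subset[r]$ with $\sum_{i\in I}(b_i-a_i)\le-1$ on the support of~$f$. Taking $s_i=Q$ on $I$ and $s_i=1$ elsewhere gives $Z(s)\le1/4$.

Suppose that $K_a>0$. The lower bound is clear. For $\Pi$ as in Theorem~\ref{t:lor} and nonnegative linear forms $H,H_1,H_2$, we have
\begin{equation}\label{eq:rKT}
\langle H^2\Pi\rangle\,\langle H_1H_2\Pi\rangle\,\le\,2\,\langle HH_1\Pi\rangle\,\langle HH_2\Pi\rangle .
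\end{equation}
Indeed, we may assume that $\langle H^2\Pi\rangle>0$. The bilinear form is then negative semidefinite on~$H^\perp$. Apply the Cauchy--Schwarz inequality to the projections of $H_1$ and $H_2$, and use $\langle H_i^2\Pi\rangle\ge0$.

All $\bar a_i$ are positive, so we can put $\kappa_{ij}:=\langle h^{\bar a-\be_i+\be_j}\rangle/K_a\le Q$. Inequality \eqref{eq:rKT} with $(H,H_1,H_2)=(h_j,h_i,h_l)$ and $\Pi=h^{\bar a-\be_i-\be_j}$ gives $\kappa_{ij}\kappa_{jl}\le2\kappa_{il}$. As $\kappa_{ii}=1$, the product of the numbers $\kappa_{ij}/2$ around any directed cycle is at most one. Let $s_j$ be the largest such product along a walk ending at~$j$, including the empty walk. Then $1\le s_j\le Q^r$ and $\kappa_{ij}s_i\le2s_j$.

Let $H:=\sum_jh_j/s_j$. Consider the product of $n_0$ factors in which $h_i/s_i$ occurs $\bar a_i$ times. The \emph{ratio} of a factor is the number by which the value of $\langle\,\cdot\,\rangle$ is multiplied when this factor is replaced by~$H$. Initially, all ratios are at most~$2r$.

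Now add $\eta H$ to the factors, one at a time. If the modified factor has ratio $\varrho$, then the value is multiplied by $1+\eta\varrho$. By \eqref{eq:rKT}, the ratio of any other factor is multiplied by at most $(1+2\eta\varrho)/(1+\eta\varrho)\le1+\eta\varrho$. Since $(1+4r\eta)^{n_0}\le e^\ve\le2$, induction shows that the ratios of unmodified factors stay at most~$4r$. So the value grows by a factor of at most $e^\ve$ in total. This says that $Z(s)\le e^\ve K_a$.
\end{proof}

\subsection{Sampling}
For $b\in\nn^m$, define $\pi b\in\nn^r$ by $(\pi b)_j=\sum_{\pi(i)=j}b_i$. For a positive rational vector $t=(t_1,\ldots,t_m)$, let
\[
\Theta(t):=\sum_{b\in\nn^m}K_{w,b}\;t^b\,g(\pi b).
\]
Let $\mathsf P_t$ be the distribution on vectors $b$ proportional to the terms of this sum.

\begin{lemma}\label{l:sample}
One can sample from $\mathsf P_t$ within total variation distance $\delta'$, in time polynomial in $N$, $r$, $1/\ve$, $\log(1/\delta')$ and the bit size of~$t$.
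\end{lemma}

\begin{proof}
By homogeneity, we may assume that $t$ is integral. Let $h_1,\ldots,h_r$ be the hyperplane classes of $(\PP^{\ell+1})^r$. Let $M_\omega$ be the intersection of $\bar a_j$ general divisors in the very ample class $\eta^{-1}h_j+h_1+\cdots+h_r$, for all $j\in[r]$. It is smooth and irreducible of dimension~$\ell$. The bundles $L_i=t_ih_{\pi(i)}$ define the volume weight $\omega(b)=\eta^{-n_0}\,t^b\,g(\pi b)$.

For $b\in\nn^r$, the number $\bar b!\,g(b)$ is the permanent of a matrix with entries $\eta$ and $1+\eta$. Moving one unit of $b$ changes one column of this matrix, and changes $\bar b!$ by a factor of at most $\ell+1$. So $\omega$ is $R$-balanced with $R=(\ell+1)(1+\eta^{-1})$. Next,
\[
g(b)\,=\,\sum_{c\le\bar a,\ c\le\bar b}\eta^{n_0-|c|}\,(n_0-|c|)!\;\prod_{j=1}^r\binom{\bar a_j}{c_j}\frac1{(\bar b_j-c_j)!}\,.
\]
Grouping the terms by $|c|$ reduces this to a product of $r$ polynomials in one variable. Hence a step of the walk on $\Gamma$ takes polynomial time.

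Start the walk at a path given by Lemma~\ref{l:branch}. By the second claim of Theorem~\ref{t:gap}, the logarithm of its stationary probability is polynomially bounded. So by the first claim, the walk mixes in polynomial time, see e.g.\ \cite[Ch.~12]{LP17}. Accept the final vertex $\bw$ with probability $\omega(\bw)/\nu(\bw)$, and otherwise start again. At stationarity, the acceptance probability is at least $1/(8N^4R)$, and the content of an accepted vertex has distribution~$\mathsf P_t$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:prod}}
Put $t_i(s):=\alpha_is_{\pi(i)}$, so that $Z(s)=s^{-a}\,\Theta(t(s))$. The algorithm has two stages. In both, real parameters are rounded to rationals with inverse polynomial relative error.

\emph{Finding the weights.} The function $\theta\mapsto\log Z(e^\theta)$ is convex on the box $[0,r\log Q]^r$. Its gradient is the expectation of $\pi b-a$ under $\mathsf P_{t(e^\theta)}$, and this random vector has norm at most~$2\ell$. By Lemma~\ref{l:sample} and Hoeffding's inequality, we can estimate the gradient within any inverse polynomial error.

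Let $\varDelta$ be the diameter of the box. Run $J$ steps of projected gradient descent, with gradient errors at most $\ve/(2\varDelta)$. The value at the average of the iterates exceeds the minimum by at most $\ve/2+O(\ell\varDelta/\sqrt J)$. So in polynomial time we find $s$ with $Z_*\le Z(s)\le e^\ve Z_*$.

\emph{Estimating $Z(s)$.} Let $t^0_i:=Q_1^{\,i}$, where $Q_1:=\lceil 2(mNR)^\ell/\ve\rceil$ and $R$ is as above. Any two values of $g$ differ by a factor of at most~$R^\ell$. By $\S$\ref{ss:sch}, the sum $\Theta(t^0)$ is within a factor of $1+\ve/2$ of its term $b=\code(w)$, which is known.

Join $t^0$ to $t(s)$ by polynomially many steps $t\mapsto t'$, each changing every $\log t_i$ by at most $1/\ell$. The ratio $\Theta(t')/\Theta(t)$ is the expectation under $\mathsf P_t$ of $(t'/t)^b$, which lies in $[e^{-1},e]$. We estimate each ratio by sampling and multiply the results. This gives $\hat Z$ with $e^{-\ve}Z(s)\le\hat Z\le e^\ve Z(s)$.

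There are polynomially many estimates in the two stages. So all of them succeed with probability at least $1-\delta$, in time polynomial in $\log(1/\delta)$ and the other parameters. Return $0$ if $\hat Z<1/2$, and return $\hat Z$ otherwise. Since $K_a$ is an integer, Lemma~\ref{l:tilt} shows that the output lies between $e^{-\ve}K_a$ and $e^{3\ve}K_a$. Replacing $\ve$ by $\ve/10$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{t:pieri}}
Choose $n$ with $w\in S_n$ and all $l_j<n$. Duality on the variety of complete flags in $\cc^n$ sends $\mathsf e_b(x_1,\ldots,x_l)$ to $\mathsf h_b(x_1,\ldots,x_{n-l})$, and $\Sch_w$ to $\Sch_{w_\circ ww_\circ}$. So it suffices to treat the first product. Adding factors with $b_j=0$ and sorting, we may assume that $l_1\le\cdots\le l_m$ take every value in $[n-1]$. The desired coefficient is the integral of the product over $X^u$, where $u=w_\circ w$.

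Consider the tuples $(F,z_1,\ldots,z_m)$ with $F\in X^u$ and $z_j\in\PP(F_{l_j})$. Let $\zeta_j$ be the hyperplane class of~$z_j$. The pushforward of $\zeta_j^{\,b_j+l_j-1}$ from $\PP(F_{l_j})$ is $\mathsf h_{b_j}(x_1,\ldots,x_{l_j})$. General lines $z_j$ determine~$F$, so the variety of tuples maps birationally onto its image $Y\subset(\PP^{n-1})^m$. Hence the coefficient equals $\int_Y\prod_j\zeta_j^{\,b_j+l_j-1}$.

The cone over $Y$ is an irreducible variety of $m\times n$ matrices, stable under triangular row and column operations. It is the matrix Schubert variety of the partial permutation which sends the first $j$ with $l_j=l$ to $u(l)$, for each $l\in[n-1]$. Extend this to a permutation $\tilde u$ with no descents after $m$, by sending the other $j\in[m]$ to $n+1,n+2,\ldots$ in order. Then $[Y]=\Sch_{\tilde u}(\zeta_1,\ldots,\zeta_m)$ by \cite{Ful92,KM05}. So the coefficient is $K_{\tilde u,a}$ with $a_j=n-l_j-b_j$, and is zero if some $a_j<0$. Now apply Theorem~\ref{t:main}. \qed

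\section{Final remarks and open problems}\label{s:fin}

\subsection{}\label{ss:fin-LR}
Is there an FPRAS for all Schubert coefficients? We do not know this even for LR coefficients. Theorem~\ref{t:prod} does not answer the question, because of the cancellation in~\eqref{eq:PS}. The next case to try is Theorem~\ref{t:pieri} for products which mix the two kinds of special classes. Our proof does not extend directly. Lemma~\ref{l:D} relies on the fact that, once the heavy variables are removed, the remaining flag is spanned by vectors of smaller weight.

\subsection{}
For the stretched Schubert--Kostka numbers $K_{d*w,\,da}$ studied in \cite{PS26,Ale26}, our running time is polynomial in $n$ and~$d$. The exact algorithm for Schubert coefficients in \cite{PS26} is polynomial in $\log d$ when $n$ is fixed. It would be interesting to have both features, that is, an FPRAS when $\code(w)$ and $a$ are written in binary.

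\subsection{}
The exponent in Theorem~\ref{t:gap} comes from crude degree bounds, notably in Lemma~\ref{l:minor}, and is surely not sharp. Both the statement and the walk are combinatorial. Is there a proof which avoids algebraic surfaces?

\end{document}
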